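\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A short proof of the endpoint bilinear estimate]{A short proof of the endpoint bilinear restriction estimate for the paraboloid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sharp $L^2$ bilinear restriction estimate for the paraboloid is due to Tao, and its endpoint to J.~Lee and to Yang. We give a short proof of the whole theorem, endpoint included, which uses neither wave packets nor induction on scales. It rests on a $TT^*$ argument and one non-stationary phase estimate.
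\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $n\ge2$. We parametrize the paraboloid in $\R^{n+1}$ by $\sigma(\xi)=(\xi,-|\xi|^2/2)$ and write its adjoint restriction operator as
\[
\E f(z)=\int_{\R^n}e^{2\pi i z\cdot\sigma(\xi)}f(\xi)\,d\xi,\qquad z=(x,t)\in\R^n\times\R .
\]
Thus $\E f$ is a free Schr\"odinger wave. The $L^2$ bilinear restriction problem asks for which $p$ the product of two waves with separated frequencies lies in $L^p$. Such estimates imply linear restriction estimates \cite{TVV} and are closely tied to null form estimates \cite{T1,LV}.

For the cone, Wolff \cite{W} obtained the range $p>\frac{n+3}{n+1}$, and Tao \cite{T1} reached the endpoint. For the paraboloid the same open range is due to Tao \cite{T2}; see \cite{B,C} for more general surfaces. The endpoint for the paraboloid is the main theorem of J.~Lee \cite{L}. Yang \cite{Y} gave another proof, by a method of descent, which also covers mixed norms. Both endpoint proofs adapt the scheme of \cite{T1}. They need a wave packet decomposition with constants close to $1$, an induction on scales, and an auxiliary induction that keeps track of the concentration of energy.

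Our purpose is to prove the theorem without this machinery.

\begin{thm}\label{thm:main}
Let $V_1,V_2\subset\R^n$ be disjoint compact sets and let $\frac{n+3}{n+1}\le p\le\infty$. Then
\begin{equation}\label{main}
\|\E f_1\,\E f_2\|_{L^p(\R^{n+1})}\le C\|f_1\|_2\|f_2\|_2
\end{equation}
for all $f_j\in L^2(\R^n)$ supported in $V_j$, where $C$ depends only on $n,V_1,V_2$.
\end{thm}

Theorem 1.1 of \cite{L} is the case $V_j=\{1/2\le|\xi|\le4,\ \angle(\xi,(-1)^{j-1}e_1)\le\pi/4\}$, combined with Plancherel's theorem.

We test the product against a function $F$ and regard the resulting form as an operator $T_F$ on $L^2(\R^n)$. If $F$ and $G$ are separated by a distance $d$ in time, we show that $T_F^*T_G$ and $T_FT_G^*$ have norm $O(d^{-(n-1)/2}\|F\|_2\|G\|_2)$. If they also live on time intervals of length $d$, conservation of energy gives the bound $O(d^2\|F\|_\infty\|G\|_\infty)$. The two bounds balance exactly in $L^{(n+3)/2}$, the dual of the endpoint space. To finish, we cut the time axis into an interval, its exterior, and a gap between them. The first two pieces are almost orthogonal, and the gap carries little of $F$.

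Several ingredients have well-known sources. The dyadic decomposition of the kernel and the use of $TT^*$ go back to Fefferman, Stein and Tomas \cite{F,To}. Interpolation between time-separated pieces is as in Keel--Tao \cite{KT}. Operators like $T_F$ appear in the work of Frank, Lewin, Lieb and Seiringer \cite{FLLS}. The geometry behind Lemma~\ref{lem:corr} is the one found by Tao \cite{T2}, and Proposition~\ref{prop:sep} takes the place of the $L^2$ estimate for non-local wave packets in \cite{W,T2}. Lemma~\ref{lem:two} is a two-term form of the Cotlar--Stein lemma. Dividing time according to the mass of a function is the idea of Christ--Kiselev \cite{CK}, and we choose the division with a concentration function, as in Lions \cite{Li}. What appears to be new is Proposition~\ref{prop:sep}, its direct proof, and the observation that it suffices for the endpoint. No restriction or Strichartz estimate is used.

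In Section~\ref{sec:mixed} we note that the same proof gives Yang's mixed norm theorem, together with the estimate in $L^{4/3}_tL^2_x$ for $n=2$ that was left open in \cite{Y}.

\medskip
\noindent\underline{\textsc{Notation}}. We put $e(s)=e^{2\pi is}$. Constants in $\lesssim$ and $\sim$ may depend on $n,V_1,V_2$, on orders of differentiation, and on the exponent $N>n+1$, which is arbitrary. A norm without a subscript is the operator norm on $L^2(\R^n)$. The letters $F,G,W$ always denote bounded, compactly supported measurable functions on $\R^{n+1}$. For $I\subset\R$ we write $F_I=F\,1_{\R^n\times I}$.

We use the non-stationary phase estimate in the following form \cite[Theorem 7.7.1]{H}. Suppose that $A$ ranges over a bounded subset of $C_c^\infty$, that $\Phi$ is real and smooth near $\supp A$, and that $|\nabla\Phi|\gtrsim\lambda$ and $|\partial^\alpha\Phi|\lesssim\lambda$ on $\supp A$ for $|\alpha|\ge1$. Then
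\begin{equation}\label{nsp}
\Big|\int e(\Phi)A\Big|\lesssim(1+\lambda)^{-N}.
\end{equation}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\noindent Here we deduce the theorem from two propositions, which are proved in Sections~\ref{sec:sep} and~\ref{sec:rec}. Since \eqref{main} is trivial for $p=\infty$, we only need to treat
\[
p=\frac{n+3}{n+1},\qquad p'=\frac{n+3}2 .
\]
Let $\delta=\dist(V_1,V_2)/100$. After a finite decomposition we may assume that $f_j$ is supported in a ball $B(c_j,\delta)$ with $c_j\in V_j$. Let $B_j$ be the closed ball of radius $4\delta$ about $c_j$. Since $|c_1-c_2|\ge100\delta$,
\begin{equation}\label{trans}
(\eta-\xi)\cdot(\eta'-\xi')\ge\tfrac12|c_1-c_2|^2\qquad\text{for }\xi,\xi'\in B_1,\ \ \eta,\eta'\in B_2 .
\end{equation}
Fix $a_j\in C_c^\infty(B(c_j,2\delta))$ with $0\le a_j\le1$ and $a_j=1$ on $B(c_j,\delta)$, and set $E_jf=\E(a_jf)$. By Plancherel's theorem and the Cauchy--Schwarz inequality,
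\begin{equation}\label{energy}
\|E_jf(\cdot,t)\|_{L^2(\R^n)}\le\|f\|_2,\qquad\|E_jf\|_\infty\lesssim\|f\|_2 .
\end{equation}
Define the operator $T_F=E_1^*FE_2$ on $L^2(\R^n)$, that is,
\[
\langle T_Fg,f\rangle=\int_{\R^{n+1}}F\,E_2g\,\overline{E_1f}\,dz .
\]
Its adjoint $T_F^*=E_2^*\overline FE_1$ has the same form with the indices exchanged. From \eqref{energy} we get
\begin{equation}\label{triv}
\|T_F\|\le\|F\|_{L^1_tL^\infty_x},\qquad\|T_F\|\lesssim\|F\|_1 .
\end{equation}

The first proposition contains all the Fourier analysis in the proof.

\begin{prop}\label{prop:sep}
Let $I,J\subset\R$ be measurable sets with $\dist(I,J)\ge d>0$. Then
\[
\|T_{F_I}^*T_{G_J}\|+\|T_{F_I}T_{G_J}^*\|\lesssim d^{-\frac{n-1}2}\|F\|_2\|G\|_2 .
\]
\end{prop}

\begin{defn}\label{def:K}
For $L>0$, let $\K(L)$ be the supremum of $\|T_W\|$ over all $W$ supported in $[-L,L]^{n+1}$ with $\|W\|_{p'}=1$.
\end{defn}

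By \eqref{triv} and H\"older's inequality, $\K(L)$ is finite. The second proposition is a consequence of the first.

\begin{prop}\label{prop:rec}
There is a constant $C$ such that for all $L>0$ and all integers $m\ge1$,
\[
\K(L)\le\big((3/4)^{1/p'}+m^{-1/p'}\big)\K(L)+Cm^{1/2}.
\]
\end{prop}

Fix $m=m(n)$ so large that $(3/4)^{1/p'}+m^{-1/p'}<1$. Then $\K(L)\lesssim1$ uniformly in $L$. By duality,
\[
\|E_1f_1\,E_2f_2\|_{L^p([-L,L]^{n+1})}\le\K(L)\|f_1\|_2\|f_2\|_2 .
\]
Letting $L\to\infty$ proves Theorem~\ref{thm:main}.\qed

\section{Preliminaries on the kernels}

\noindent The operator $E_jE_j^*$ is convolution with the bounded function $K_j=\E(a_j^2)$. We record the standard description of this kernel. Put
\[
\Lambda_j=\{t(\xi,1):t\in\R,\ \xi\in B_j\},\qquad
\Omega^\pm=\{(x,t)\in\Lambda_1:\tfrac12\le\pm t\le2\},\qquad
\psi(x,t)=\frac{|x|^2}{2t}.
\]
The sets $\Omega^\pm$ are compact and convex. The function $\psi$ is homogeneous of degree one, and
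\begin{equation}\label{grad}
\nabla\psi(x,t)=\sigma(x/t).
\end{equation}

\begin{lem}\label{lem:ker}
We have $|K_j(z)|\lesssim(1+|z|)^{-N}$ for $z\notin\Lambda_j$. Moreover,
\[
K_1=k_0+\sum_\pm\sum_{R=1,2,4,\dots}k_R^\pm,\qquad k_R^\pm(z)=R^{-n/2}e(\psi(z))A_R^\pm(z/R),
\]
where $|k_0(z)|\lesssim(1+|z|)^{-N}$, and $A_R^\pm$ is supported in $\Omega^\pm$ with $|\partial^\alpha A_R^\pm|\lesssim1$ uniformly in $R$.
\end{lem}

\begin{proof}
If $|x-tc_j|\ge3\delta|t|$, then $|\nabla_\xi(z\cdot\sigma(\xi))|=|x-t\xi|\gtrsim|z|$ on $\supp a_j$. So \eqref{nsp} gives
\begin{equation}\label{off}
|K_j(z)|\lesssim(1+|z|)^{-N}\qquad\text{when }|x-tc_j|\ge3\delta|t| .
\end{equation}
This contains the first assertion. Completing the square and using the Fourier transform of a Gaussian, we find for $t\ne0$ that
\[
K_1(x,t)=(it)^{-n/2}e(\psi(x,t))\,b\Big(\frac xt,\frac1t\Big),\qquad
b(\omega,\tau)=\int e\Big(\omega\cdot y+\frac{\tau|y|^2}2\Big)\widehat{a_1^2}(y)\,dy .
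\]
All derivatives of $b$ are bounded. Choose smooth functions $0\le\chi,\beta\le1$ such that $\supp\chi\subset B_1$, $\chi=1$ on $B(c_1,3\delta)$, $\supp\beta\subset(\frac12,2)$, and $\sum_{R=1,2,4,\dots}\beta(t/R)=1$ for $t\ge1$, this sum being at most $1$ for all $t$. Then
\[
k_R^\pm(x,t):=\beta(\pm t/R)\chi(x/t)K_1(x,t)
\]
has the stated form, with $A_R^\pm(x,t)=(it)^{-n/2}\beta(\pm t)\chi(x/t)\,b(x/t,1/(Rt))$. The remainder satisfies $|k_0|\le|K_1|$, and outside a bounded set it is supported where \eqref{off} applies.
\end{proof}

\section{Proof of Proposition \ref{prop:sep}}\label{sec:sep}

\noindent In the next two lemmas $k=R^{-n/2}e(\psi)A(\cdot/R)$ is one of the kernels $k_R^\pm$, and $\Omega$ is the corresponding set $\Omega^\pm$. The first lemma says that two translates of $k$ are almost orthogonal with respect to the density of a wave of the second family, provided that they are displaced along $\Lambda_2$.

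\begin{lem}\label{lem:corr}
Let $\|h\|_2=1$ and
\[
H(z,z')=\int_{\R^{n+1}}k(w-z)\overline{k(w-z')}\,|E_2h(w)|^2\,dw .
\]
Then $|H(z,z')|\lesssim R^{1-n}$ for all $z,z'$, and
\begin{equation}\label{corr}
|H(z,z')|\lesssim R^{1-n}(1+|z-z'|)^{-N}\qquad\text{if }z-z'\in\Lambda_2 .
\end{equation}
\end{lem}

\begin{proof}
The first bound follows from \eqref{energy}, because $|k|\lesssim R^{-n/2}$ and $k$ is supported in a time interval of length $O(R)$.

Translating $E_2h$ only modulates $h$, and $\Lambda_2=-\Lambda_2$. So for \eqref{corr} it suffices to estimate $H(-z,0)$ with $z=t(\zeta,1)$, $\zeta\in B_2$. Note that $|z|\sim|t|$. Expanding $|E_2h|^2$ and replacing $w$ by $Rw$, we obtain
\begin{equation}\label{expand}
H(-z,0)=R\iint\mathcal I(\eta,\eta')\,(a_2h)(\eta)\,\overline{(a_2h)(\eta')}\,d\eta\,d\eta',
\end{equation}
where
\begin{align*}
\mathcal I(\eta,\eta')&=\int e(\Phi(w))\,A(w+z/R)\overline{A(w)}\,dw,\\
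\Phi(w)&=R\big(\psi(w+z/R)-\psi(w)\big)+Rw\cdot\big(\sigma(\eta)-\sigma(\eta')\big).
\end{align*}
Fix $\eta,\eta'\in B_2$ and let $\lambda=|z|+R|\eta-\eta'|$. We check the hypotheses of \eqref{nsp}.

On the support of the amplitude, both $w$ and $w+z/R$ lie in the convex set $\Omega$. The first term of $\Phi$ equals $\int_0^1z\cdot\nabla\psi(w+\theta z/R)\,d\theta$, so all its derivatives are $O(|z|)$ there. Hence
\begin{equation}\label{der}
|\partial^\alpha\Phi|\lesssim\lambda\quad(|\alpha|\ge1),\qquad|\nabla\Phi|\ge R|\eta-\eta'|-C|z| .
\end{equation}
Write $w=s(\xi',1)$ and $w+z/R=(s+t/R)(\xi,1)$, where $\xi,\xi'\in B_1$ and $|s|\sim1$. Comparing these two expressions gives
\[
R(\xi-\xi')=\frac ts(\zeta-\xi),
\]
and \eqref{grad} gives
\[
\nabla\Phi=R\big(\sigma(\xi)-\sigma(\xi')\big)+R\big(\sigma(\eta)-\sigma(\eta')\big).
\]
For every $\omega\in\R^n$ we have the identity
\[
\big(\sigma(\xi)-\sigma(\xi')\big)\cdot(\omega,1)=(\xi-\xi')\cdot\Big(\omega-\frac{\xi+\xi'}2\Big),
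\]
and likewise for $\eta,\eta'$. The choice $\omega=(\eta+\eta')/2\in B_2$ annihilates the second term of $\nabla\Phi$. By \eqref{trans}, therefore,
\[
|\nabla\Phi\cdot(\omega,1)|=\Big|\frac ts\,(\zeta-\xi)\cdot\Big(\omega-\frac{\xi+\xi'}2\Big)\Big|\gtrsim|z| .
\]
Together with \eqref{der} this shows that $|\nabla\Phi|\gtrsim\lambda$. Now \eqref{nsp}, with $2N$ in place of $N$, yields
\[
|\mathcal I(\eta,\eta')|\lesssim(1+|z|)^{-N}(1+R|\eta-\eta'|)^{-N}.
\]
Since $\int_{\R^n}(1+R|\eta|)^{-N}d\eta\lesssim R^{-n}$, Young's inequality in \eqref{expand} gives \eqref{corr}.
\end{proof}

\begin{lem}\label{lem:key}
If $\|g\|_2=\|h\|_2=1$, then
\[
\int_{\R^{n+1}}|k*(G\,E_2g)|^2\,|E_2h|^2\,dw\lesssim R^{1-n}\|G\|_2^2 .
\]
\end{lem}

\begin{proof}
Fix $w$ and put $\phi(z)=k(w-z)G(z)$. Then $k*(G\,E_2g)(w)=\langle g,E_2^*\overline\phi\rangle$, and so
\[
|k*(G\,E_2g)(w)|^2\le\|E_2^*\overline\phi\|_2^2
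=\iint K_2(z-z')\,k(w-z)\overline{k(w-z')}\,G(z)\overline{G(z')}\,dz\,dz' .
\]
Multiply by $|E_2h(w)|^2$ and integrate in $w$. The right side becomes
\[
\iint K_2(z-z')H(z,z')\,G(z)\overline{G(z')}\,dz\,dz' .
\]
We have $|K_2(z-z')H(z,z')|\lesssim R^{1-n}(1+|z-z'|)^{-N}$ for all $z,z'$. Indeed, if $z-z'\in\Lambda_2$ the decay comes from $H$, by Lemma~\ref{lem:corr}. Otherwise it comes from $K_2$, by Lemma~\ref{lem:ker}. Young's inequality completes the proof.
\end{proof}

We can now prove Proposition~\ref{prop:sep}. By the symmetry between the two indices it is enough to bound $T_{F_I}^*T_{G_J}$. For $\|g\|_2=\|h\|_2=1$,
\[
\langle T_{G_J}g,T_{F_I}h\rangle=\int\big(K_1*(G_J\,E_2g)\big)\,\overline{F_I\,E_2h}\,dw .
\]
Only the values of $K_1(x,t)$ with $|t|\ge d$ enter this integral. We insert the decomposition of Lemma~\ref{lem:ker}. By Young's inequality and the $L^\infty$ bound in \eqref{energy}, the contribution of $k_0$ is
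\[
\lesssim\|k_0\|_{L^1(|t|\ge d)}\|F\|_2\|G\|_2\lesssim d^{-\frac{n-1}2}\|F\|_2\|G\|_2 .
\]
The kernel $k_R^\pm$ contributes only if $R\ge d/2$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:key}, its contribution is $O(R^{-(n-1)/2}\|F\|_2\|G\|_2)$. Since $n\ge2$, summing over dyadic $R\ge d/2$ gives the proposition.\qed

\section{Proof of Proposition \ref{prop:rec}}\label{sec:rec}

\noindent Let $I,J\subset\R$ have finite measure and $\dist(I,J)\ge d>0$. By \eqref{triv}, the norms in Proposition~\ref{prop:sep} are also at most $|I||J|\,\|F\|_\infty\|G\|_\infty$. We interpolate these two bounds by the bilinear Riesz--Thorin theorem \cite[Theorem 4.4.1]{BL}, applied to $(\overline F,G)$ and to $(F,\overline G)$ respectively. The $L^2$ bound receives the weight $2/p'=\frac4{n+3}$, and we get
\begin{equation}\label{orth}
\|T_{F_I}^*T_{G_J}\|+\|T_{F_I}T_{G_J}^*\|\lesssim\Big(\frac{|I||J|}{d^2}\Big)^{\gamma}\|F\|_{p'}\|G\|_{p'},\qquad\gamma=\frac{n-1}{n+3}\in(0,1).
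\end{equation}
We combine this with two elementary lemmas.

\begin{lem}\label{lem:two}
Bounded operators $S,T$ on a Hilbert space satisfy
\[
\|S+T\|\le\max(\|S\|,\|T\|)+\big(2\|S^*T\|+\|ST^*\|\big)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $Pf=(Sf,Tf)$. Then $\|S+T\|^2\le\|P^*P\|+2\|S^*T\|$, and
\[
\|P^*P\|=\|PP^*\|=\left\|\begin{pmatrix}SS^*&ST^*\\TS^*&TT^*\end{pmatrix}\right\|\le\max(\|S\|,\|T\|)^2+\|ST^*\| .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:gap}
Let $\mu$ be an absolutely continuous probability measure on $\R$ with compact support, and let $m\ge1$ be an integer. There are a closed interval $I$ and a number $d>0$ with $|I|\le3md$ such that the sets
\[
M=\{t:0<\dist(t,I)\le d\},\qquad J=\{t:\dist(t,I)>d\}
\]
satisfy $\mu(I)\le3/4$, $\mu(J)\le3/4$ and $\mu(M)\le1/m$.
\end{lem}

\begin{proof}
The function $Q(\ell)=\max_c\mu([c-\ell,c+\ell])$ is continuous and increases from $0$ to $1$. Choose $\ell>0$ and $c$ with $\mu([c-\ell,c+\ell])=Q(\ell)=1/4$. Then $\mu([c-3\ell,c+3\ell])\le3Q(\ell)=3/4$. Put $d=2\ell/m$ and divide $\{\ell<|t-c|\le3\ell\}$ into $m$ shells $\{\rho<|t-c|\le\rho+d\}$. One of them, which we call $M$, has measure at most $1/m$. For this $\rho$ the interval $I=[c-\rho,c+\rho]$ lies between $[c-\ell,c+\ell]$ and $[c-3\ell,c+3\ell]$. Hence $1/4\le\mu(I)\le3/4$ and $|I|\le6\ell=3md$.
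\end{proof}

Let $W$ be supported in $[-L,L]^{n+1}$ with $\|W\|_{p'}=1$. Apply Lemma~\ref{lem:gap} to the measure $\mu(X)=\|W_X\|_{p'}^{p'}$, and write
\[
T_W=T_{W_I}+T_{W_J}+T_{W_M}.
\]
By Definition~\ref{def:K},
\[
\|T_{W_I}\|,\ \|T_{W_J}\|\le(3/4)^{1/p'}\K(L),\qquad\|T_{W_M}\|\le m^{-1/p'}\K(L).
\]
The set $J$ is the disjoint union of the sets $J_\nu=\{t:2^\nu d<\dist(t,I)\le2^{\nu+1}d\}$, $\nu\ge0$. We have $|J_\nu|=2^{\nu+1}d$ and $\dist(I,J_\nu)=2^\nu d$. So \eqref{orth} gives
\[
\|T_{W_I}^*T_{W_J}\|+\|T_{W_I}T_{W_J}^*\|\lesssim\sum_{\nu\ge0}\Big(\frac{3md\cdot2^{\nu+1}d}{(2^\nu d)^2}\Big)^\gamma=\sum_{\nu\ge0}(6m2^{-\nu})^\gamma\lesssim m .
\]
By Lemma~\ref{lem:two},
\[
\|T_W\|\le\|T_{W_I}+T_{W_J}\|+\|T_{W_M}\|\le(3/4)^{1/p'}\K(L)+Cm^{1/2}+m^{-1/p'}\K(L).
\]
Taking the supremum over $W$ proves the proposition.\qed

\section{Mixed norms}\label{sec:mixed}

\noindent This section is not needed for Theorem~\ref{thm:main}. Constants here may also depend on $q$ and $r$.

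\begin{thm}\label{thm:mixed}
Let $1<r\le2$ and $1<q<\infty$ satisfy $\frac1q=\frac{n+1}2\big(1-\frac1r\big)$. Then, for $f_1,f_2$ as in Theorem~\ref{thm:main},
\[
\|\E f_1\,\E f_2\|_{L^q_tL^r_x}\lesssim\|f_1\|_2\|f_2\|_2 .
\]
\end{thm}

This is due to Yang \cite{Y}, except when $n=2$ and $(q,r)=(4/3,2)$. The case $q=1$, which occurs for $n\ge3$, is not reached by our argument.

\begin{proof}
Interpolate Proposition~\ref{prop:sep}, with weight $2/r'$, against the first bound in \eqref{triv}. This gives
\[
\|T_{F_I}^*T_{G_J}\|+\|T_{F_I}T_{G_J}^*\|\lesssim d^{-\frac{n-1}{r'}}\|F_I\|_{L^r_tL^{r'}_x}\|G_J\|_{L^r_tL^{r'}_x}.
\]
The hypotheses imply that $\gamma:=\frac1r-\frac1{q'}=\frac{n-1}{2r'}\in(0,1)$. By H\"older's inequality in $t$, we obtain \eqref{orth} with this $\gamma$ and with $L^{q'}_tL^{r'}_x$ in place of $L^{p'}$. Use the same norm in Definition~\ref{def:K}. Since $q'<\infty$, we may take $\mu(X)=\int_X\|W(\cdot,t)\|_{r'}^{q'}\,dt$ in Section~\ref{sec:rec}. Proposition~\ref{prop:rec} then holds with $q'$ in place of $p'$, and we conclude as in Section~\ref{sec:main}.
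\end{proof}

\end{document}
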